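\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\cond}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\N}{\mathbb N}
\newcommand{\MM}{\mathbb M}
\newcommand{\ulim}{\lim_{\mathscr U}}

\begin{document}

\title[A non-primary rearrangement invariant space]
{A rearrangement invariant function space\\ which is not primary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct a reflexive rearrangement invariant function space on $[0,1]$ which is not primary.
  Either one of its Boyd indices can be prescribed in $(1,\infty)$, so neither index condition can
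  be removed from the classical primarity theorem for such spaces.
  The obstruction is a Fredholm index, which factorization of the identity does not detect.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent
The scalars may be real or complex. We write $L^p=L^p[0,1]$, and $p'$ is the exponent conjugate
to~$p$. A lattice norm on an ideal of measurable functions is \emph{rearrangement invariant}
(r.i.) if the ideal and the norm are invariant under passing to equimeasurable functions.
For \emph{r.i.\ function spaces} $L^\infty\subset X\subset L^1$ we
follow~\cite[Section~2.a]{lt}. Whenever such a space is separable, the Haar system is a monotone
basis for it.

For $s>0$ let $D_sf(x)=f(x/s)$, where $f$ is extended by zero outside $[0,1]$. These operators are
bounded on every r.i.\ function space $X$. In particular, the functions in $X$ supported on one
half of $[0,1]$ form a copy of $X$, and $X$ is isomorphic to $X\oplus X$.
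The \emph{Boyd indices} $1\le p_X\le q_X\le\infty$ are given by
\begin{equation*}
  p_X=\lim_{s\to\infty}\frac{\log s}{\log\|D_s\|}
  \qquad\text{and}\qquad
  q_X=\lim_{s\to0}\frac{\log s}{\log\|D_s\|}.
\end{equation*}

A Banach space $X$ is called \emph{primary} if in each decomposition $X=W\oplus Z$ one of the
summands is isomorphic to $X$. It has the \emph{primary factorization property} if for each
bounded operator $T$ on $X$ there are bounded operators $R,S$ on $X$ such that $STR=\Id$ or
$S(\Id-T)R=\Id$.

\section{Main Results}\label{sec:results}

\noindent
A separable r.i.\ function space on $[0,1]$ is primary if $1<p_X$ and $q_X<\infty$,
see~\cite[Theorem~2.d.11]{lt}. Our first result answers in the negative the question whether all
separable r.i.\ function spaces on $[0,1]$ are primary.

\begin{thm}\label{thm:main}
  Let $1<q<\infty$. There is a separable, reflexive r.i.\ function space $X$ on $[0,1]$ with
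  $p_X=1$ and $q_X=q$ which is not primary. More precisely, there is a positive projection $P$
  from $X$ onto the closed span of a sequence of disjointly supported functions, such that
  neither $P(X)$ nor $(\Id-P)(X)$ is isomorphic to $X$.
  Consequently, $X^*$ is a non-primary r.i.\ function space with Boyd indices $q'$ and $\infty$.
\end{thm}

We will deduce Theorem~\ref{thm:main} from the following strong failure of the
Schroeder--Bernstein property.

\begin{thm}\label{thm:many}
  The space $X$ can be chosen to have complemented subspaces $Z_\Gamma$,
  $\Gamma\subset\{2,3,\dots\}$, such that
  \begin{enumerate}[(i)]
  \item $Z_\emptyset=X$, and each $Z_\Gamma$ contains a complemented copy of $X$;
  \item if $Z_\Gamma$ is isomorphic to $Z_\Delta$, then the symmetric difference of $\Gamma$ and
    $\Delta$ is finite.
  \end{enumerate}
  In particular, there are continuum many pairwise non-isomorphic spaces which are complemented in
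  $X$ and contain a complemented copy of $X$.
\end{thm}

Proofs of primarity usually have two steps. One first establishes the primary factorization
property, and then applies Pe{\l}czy\'nski's decomposition method, for which the space has to be
isomorphic to a suitable infinite sum of copies of itself. This scheme underlies the results for
$L^p$~\cite{maurey,aeo,es}, for r.i.\ spaces with non-trivial Boyd indices (see~\cite{jmst,lt}),
and Lechner's theorem that $SL^\infty$ is primary~\cite{lechner}.
More recent examples of primary spaces are $L^1(L^p)$~\cite{lmms} and $L^p(L^1)$~\cite{aa}.
Lechner and Speckhofer~\cite{ls} carried out the first step for \emph{every} separable r.i.\
function space $X$ on $[0,1]$, and they deduced that $\ell^p(X)$ is primary. To our knowledge,
the primarity of $X$ itself has remained open. For the general relation between the two properties
we refer to Acuaviva and Kania~\cite{ak}. Theorem~\ref{thm:main} shows that the second step can
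fail for r.i.\ spaces.

The proof has two parts. In Section~\ref{sec:rigid} we combine a given sequence of r.i.\ norms
$(N_k)$ into a space $X$ on which \emph{every} operator is asymptotically bounded with respect to
$N_k$. In Section~\ref{sec:index} we choose the $N_k$ so that, for each $d\ge2$, the operators on
$X$ are represented by $d\times d$ operator matrices. The off-diagonal entries of these matrices
have norm $O(1/d)$ and do not influence the Fredholm index. An isomorphism from $X$ onto $\ker P$
would be represented by a matrix of index $-1$ with invertible diagonal, which is impossible.

Several ingredients are borrowed. The coding in Section~\ref{sec:rigid} is that of Maurey and
Rosenthal~\cite{mr}. Using a coding to control all operators on a space, and an index to
distinguish its subspaces, goes back to Gowers and Maurey~\cite{gowers,gm}, who gave the first
counterexamples to the Schroeder--Bernstein problem. Lacunary sequences of interpolation norms
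appear in~\cite{dfjp}, and the indices of the diagonal entries of an operator matrix were used by
Douady~\cite{douady}.

\section{Spaces whose operators respect a given sequence of norms}\label{sec:rigid}

\noindent
We first construct a sequence space $E$ and estimate its block sequences. Then we use $E$ to
combine a sequence of r.i.\ norms, see Theorem~\ref{thm:rigid}.

\subsection{The sequence space $E$}\hfill\\
\noindent
For non-empty finite sets $R,S\subset\N$ we write $R<S$ if $\max R<\min S$. We put
\begin{equation*}
  \varphi_S=|S|^{-1/2}\one_S
  \qquad\text{and}\qquad
  \lambda_m(x)=\sup_{|S|=m}\langle\varphi_S,|x|\rangle,\quad x\in\ell^2.
\end{equation*}
Let $\MM=\{4^{i^2}:i\in\N\}$ and
\begin{equation*}
  \theta(m)=\sum_{m'\in\MM\setminus\{m\}}\min(m/m',m'/m)^{1/2},\qquad m\in\MM.
\end{equation*}
Then $\theta(m)\le1$, and $\theta(m)\to0$ as $m\to\infty$. The Gram matrix of the vectors
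$\varphi_{\{1,\dots,m\}}$, $m\in\MM$, has row sums $1+\theta(m)\le2$, and hence norm at most $2$.
Testing these vectors against the decreasing rearrangement $x^*$ of $|x|$ gives
\begin{equation}\label{eq:bessel}
  \sum_{m\in\MM}\lambda_m(x)^2\le2\|x\|_2^2.
\end{equation}

Consider the countable set of all tuples $(n;S_1,\dots,S_r)$, where $n\in\N$, $0\le r<n$, and
$S_1<\dots<S_r$ are non-empty finite subsets of $\N$. Fix an injection $\sigma$ from this set into
$\MM$ such that $\sigma(n;S_1,\dots,S_r)\ge n$. Let $\MM_n$ be the set of values of $\sigma$ on the
tuples with first entry $n$. The sets $\MM_n$ are pairwise disjoint.
A sequence $S_1<\dots<S_n$ is called \emph{$n$-special} if
\begin{equation*}
  |S_r|=\sigma(n;S_1,\dots,S_{r-1}),\qquad1\le r\le n.
\end{equation*}
Every infinite subset of $\N$ contains $n$-special sequences for each $n$. We define
\begin{equation*}
  \|x\|_{(n)}=\sup\Big\{\sum_{r=1}^n\langle\varphi_{S_r},|x|\rangle:
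  (S_r)\text{ is $n$-special}\Big\},
  \qquad
  \|x\|_*=\Big(\sum_{n=1}^\infty\|x\|_{(n)}^4\Big)^{1/4},
\end{equation*}
and we let $E$ be the space of all scalar sequences $x$ for which
\begin{equation*}
  \|x\|_E=\max(\|x\|_2,\|x\|_*)<\infty.
\end{equation*}
The unit vectors satisfy $\|e_k\|_*^4\le\sum_{m\in\MM}m^{-2}\le1$, so
$\|x\|_2\le\|x\|_E\le\|x\|_1$. Clearly, $0\le x_i\uparrow x$ implies $\|x_i\|_E\uparrow\|x\|_E$.
Since $\|x\|_{(n)}\le\sqrt n\,\|x\|_2$, dominated convergence holds in $E$: if $|x_i|\le x\in E$ and
$x_i\to0$ coordinatewise, then $\|x_i\|_E\to0$.

By a \emph{block sequence} we mean a family $(y_i:i\in A)$ of non-negative vectors, indexed by an
infinite set $A\subset\N$, where $y_i$ is supported in a finite interval $I_i$ and $I_i<I_{i'}$ for
$i<i'$. Suppose that non-negative vectors $y_i\in E$ tend to $0$ coordinatewise. By the usual gliding
hump argument, we can pass to an infinite set $A$ of indices and find successive finite intervals
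$I_i$ such that
\begin{equation}\label{eq:hump}
  i\in I_i\quad\text{for $i\in A$},
  \qquad\text{and}\qquad
  \sum_{i\in A}\|y_i-y_i\one_{I_i}\|_E\le1.
\end{equation}

\subsection{Upper estimates for block sequences}\hfill\\
\noindent
The first lemma says that a special sequence acts on a sufficiently sparse block sequence
essentially through just one of its sets.

\begin{lem}\label{lem:ramsey}
  Let $(y_i:i\in A)$ be a block sequence with $\|y_i\|_2\le1$, let $n\in\N$ and $\delta>0$.
  There is an infinite set $B\subset A$ with the following property. For each $n$-special sequence
  $(R_r)$ there is an index $s$ such that
  \begin{equation*}
    \sum_{r=1}^n\langle\varphi_{R_r},y_i\rangle\le\delta+\langle\varphi_{R_s},y_i\rangle
  \end{equation*}
  for all $i\in B$ with at most two exceptions.
\end{lem}

\begin{proof}
  By~\eqref{eq:bessel}, at most $2n^2/\delta^2$ numbers $m\in\MM_n$ satisfy
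  $\lambda_m(y_i)>\delta/n$. Each of them is the value of $\sigma$ at exactly one tuple. Let $F_i$
  consist of the maxima of all sets which occur in these tuples. Then $|F_i|\le2n^3/\delta^2$.
  Call a triple $i<i'<i''$ in $A$ \emph{bad} if $F_{i''}$ meets $[\min I_i,\max I_{i'}]$.
  Since the cardinalities $|F_{i''}|$ are bounded, there is no infinite set all of whose triples are
  bad. By Ramsey's theorem, some infinite $B\subset A$ contains no bad triple.

  Let $(R_r)$ be $n$-special, and let $k$ be the largest element of $B$ with
  $\sum_r\langle\varphi_{R_r},y_k\rangle>\delta$. If there is no such $k$, or if fewer than two
  elements of $B$ precede it, there is nothing to prove. Otherwise, let $I$ be the smallest interval
  containing all $I_i$ with $i\in B$, $i<k$. Then $F_k\cap I=\emptyset$.
  Choose $r_0$ with $\langle\varphi_{R_{r_0}},y_k\rangle>\delta/n$. For $r<r_0$ we have
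  $\max R_r\in F_k$, and for $r\ge r_0$ we have $\max R_r\ge\min I_k$. Thus none of the numbers
  $\max R_r$ lies in $I$. As the sets $R_r$ are successive, at most one of them meets $I$.
  Taking it as $R_s$, we obtain the asserted inequality for all $i\in B\setminus\{k\}$.
\end{proof}

\begin{lem}\label{lem:average}
  Let $(y_i:i\in A)$ be a block sequence with $\|y_i\|_E\le1$. Assume that $y_i=y_i'+y_i''$, where
  $y_i',y_i''\ge0$, $\|y_i'\|_2\le\eta$ and $\|y_i''\|_\infty\to0$. Then for each $m\in\N$ there is
  an infinite set $B\subset A$ such that
  \begin{equation*}
    \Big\|\sum_{i\in S}y_i\Big\|_*\le2\eta\,m^{1/2}+12\,m^{1/4},
    \qquad S\subset B,\ |S|=m.
  \end{equation*}
\end{lem}

\begin{proof}
  The vectors $\beta_i=(\|y_i\|_{(n)})_{n}$ lie in the unit ball of $\ell^4$. Passing to a
  subsequence, we may assume that they converge coordinatewise to some $\beta$ with
  $\|\beta\|_4\le1$, and that the differences $\beta_i-\beta$ are within distance $1/m$ of
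  disjointly supported vectors of norm at most $2$. Choose $n_0\ge1$ such that
  $(\sum_{n>n_0}\beta(n)^4)^{1/4}\le1/m$. For every set $S$ of $m$ remaining indices we get
  \begin{equation}\label{eq:large-n}
    \Big(\sum_{n>n_0}\Big\|\sum_{i\in S}y_i\Big\|_{(n)}^4\Big)^{1/4}\le2+2m^{1/4}.
  \end{equation}
  Put $\delta=1/(mn_0)$. We pass to a further infinite set $B$ such that
  \begin{itemize}
  \item the conclusion of Lemma~\ref{lem:ramsey} holds for all $n\le n_0$,
  \item $\beta_i(n)\le\beta(n)+\delta$ for all $i\in B$ and $n\le n_0$,
  \item for each $m'\in\N$, at most one $i\in B$ satisfies $\lambda_{m'}(y_i'')>\delta$.
  \end{itemize}
  The last condition can be met because
  \begin{equation*}
    \lambda_{m'}(y_i'')\le\min\big(\sqrt{m'}\,\|y_i''\|_\infty,\ \|y_i''\|_1/\sqrt{m'}\big),
  \end{equation*}
  so that the sets $\{m':\lambda_{m'}(y_i'')>\delta\}$ are finite and move to infinity with $i$.

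  Let $S\subset B$ with $|S|=m$, and put
  $\gamma(n)=\sup_{m'\in\MM_n}\lambda_{m'}(\sum_{i\in S}y_i')$. By~\eqref{eq:bessel},
  $\|\gamma\|_4\le\|\gamma\|_2\le2\eta\,m^{1/2}$. If $n\le n_0$ and $(R_r)$ is $n$-special, there is
  an $s$ such that
  $\sum_r\langle\varphi_{R_r},y_i\rangle\le2\delta+\langle\varphi_{R_s},y_i'\rangle$ for all but at
  most three $i\in S$. Hence
  \begin{equation*}
    \Big\|\sum_{i\in S}y_i\Big\|_{(n)}
    \le3(\beta(n)+\delta)+2m\delta+\gamma(n)
    \le3\beta(n)+\frac5{n_0}+\gamma(n),\qquad n\le n_0.
  \end{equation*}
  The $\ell^4$ norm of the right hand side over $n\le n_0$ is at most $8+2\eta\,m^{1/2}$.
  Adding~\eqref{eq:large-n} finishes the proof.
\end{proof}

For an $n$-special sequence $(S_r)$ we call $a=\sum_{r=1}^n\varphi_{S_r}$ an \emph{$n$-special
vector}. Note that
\begin{equation}\label{eq:special}
  0\le a_i\le1,\qquad\sum_ia_i^2=n,\qquad\text{and}\qquad
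  \sum_ia_i|x(i)|\le\|x\|_E,\quad x\in E.
\end{equation}
In particular, $\|\sum_ia_ie_i\|_E\ge n$. The next lemma shows that other vectors $y_i$ can imitate
this behaviour of the $e_i$ only through their $i$-th coordinates.

\begin{lem}\label{lem:coding}
  Let $A\subset\N$ be infinite, and let $y_i$, $i\in A$, be non-negative vectors in the unit ball of
  $E$ which tend to $0$ coordinatewise and satisfy $y_i(i)\le\alpha$. For each $\varepsilon>0$
  there are $n\in\N$ and an $n$-special vector $a$ supported in $A$ such that
  \begin{equation*}
    \Big\|\sum_ia_iy_i\Big\|_E\le(\alpha+\varepsilon)n.
  \end{equation*}
\end{lem}

\begin{proof}
  By~\eqref{eq:hump}, at the cost of adding $1$ to the final estimate, we may assume that $(y_i)$ is
  a block sequence with $i\in I_i$. We may also assume that the decreasing rearrangements $y_i^*$
  converge coordinatewise to some $b\in\ell^2$. Put $\eta=\varepsilon/4$ and choose $\kappa\in\N$
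  with $\sum_{s>\kappa}b(s)^2<\eta^2$. Then choose integers $\kappa_i\ge\kappa$ which tend to
  infinity so slowly that $\sum_{\kappa<s\le\kappa_i}y_i^*(s)^2\le\eta^2$. We split
  \begin{equation*}
    y_i=x_i+y_i'+y_i'',
  \end{equation*}
  where $x_i$ consists of the $\kappa$ largest coordinates of $y_i$, and $y_i'$ of the next
  $\kappa_i-\kappa$. Thus $\|y_i'\|_2\le\eta$ and $\|y_i''\|_\infty\le\kappa_i^{-1/2}\to0$.

  Let $n\in\N$. Applying Lemma~\ref{lem:average} repeatedly to $(y_i'+y_i'')$, we choose
  $S_1<\dots<S_n$ in $A$ with $|S_r|=m_r=\sigma(n;S_1,\dots,S_{r-1})\ge n$ such that
  \begin{equation}\label{eq:tail}
    \Big\|m_r^{-1/2}\sum_{i\in S_r}(y_i'+y_i'')\Big\|_*\le2\eta+12n^{-1/4},\qquad1\le r\le n.
  \end{equation}
  Let $a$ be the associated special vector, and put $z_r=m_r^{-1/2}\sum_{i\in S_r}x_i$.
  The vector $z_r$ has at most $\kappa m_r$ non-zero coordinates, each at most $m_r^{-1/2}$.
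  Therefore $\lambda_m(z_r)\le\kappa\min(m/m_r,m_r/m)^{1/2}$, and
  \begin{equation}\label{eq:mismatch}
    \sum_{m\in\MM\setminus\{m_r\}}\lambda_m(z_r)\le\kappa\,\theta(m_r).
  \end{equation}

  Let $(R_s)$ be an $n'$-special sequence. The cardinalities $|R_s|$ are distinct elements of
  $\MM_{n'}$. If $|R_s|=m_r$, then the injectivity of $\sigma$ gives $n'=n$, $s=r$, and $R_j=S_j$
  for $j<r$. So $R_r=S_r$ for all such $r$ except possibly the largest, and in this case
  \begin{equation*}
    \langle\varphi_{R_r},z_r\rangle=\frac1{m_r}\sum_{i\in S_r}x_i(i)\le\alpha.
  \end{equation*}
  The largest such $r$ contributes at most $\|z_r\|_2\le1$. Estimating all other pairs $(s,r)$
  by~\eqref{eq:mismatch}, and using that the sets $\MM_{n'}$ are disjoint, we obtain
  \begin{equation*}
    \Big\|\sum_{r=1}^nz_r\Big\|_*
    \le\sum_{n'=1}^\infty\Big\|\sum_{r=1}^nz_r\Big\|_{(n')}
    \le\alpha n+1+\kappa n\sup_{m\ge n}\theta(m).
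  \end{equation*}
  Together with~\eqref{eq:tail} and $\|\sum_ia_iy_i\|_2\le\sqrt n$, this yields
  $\|\sum_ia_iy_i\|_E\le(\alpha+\varepsilon/2+o(1))n$ as $n\to\infty$. We take $n$ large.
\end{proof}

\subsection{Asymptotic boundedness of operators}\hfill\\
\noindent
Let $1<q<\infty$, and let $(N_k:k\in\N)$ be r.i.\ norms defined on $L^1$ which satisfy the following
conditions.
\begin{enumerate}[\quad(N1)]
\item For each $k$ there is a constant $c_k$ with $N_k(f)\le c_k\|f\|_1$ for all $f\in L^1$.
\item $\sum_kN_k(f)\le\|f\|_q$ for all $f\in L^q$.
\item The set $\{f\in L^1:\sup_kN_k(f)\le1\}$ is bounded in $L^1$ and uniformly integrable.
\end{enumerate}
We define
\begin{equation}\label{eq:X}
  X=\{f\in L^1:\|f\|_X<\infty\},
  \qquad\text{where}\qquad
  \|f\|_X=\big\|(N_k(f))_{k}\big\|_E.
\end{equation}
(We do not insist on the normalization $\|\one\|_X=1$, which is a matter of scaling.)

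\begin{thm}\label{thm:rigid}
  The space $X$ is a separable, reflexive r.i.\ function space. For each bounded operator
  $T:X\to X$ there are numbers $\varepsilon_k\to0$ such that
  \begin{equation}\label{eq:rigid}
    N_k(Tf)\le\|T\|\,N_k(f)+\varepsilon_k\|f\|_X,\qquad f\in X,\ k\in\N.
  \end{equation}
\end{thm}

\begin{proof}
  By (N2) we have $\|f\|_X\le\|f\|_q$, and by (N3) the unit ball of $X$ is bounded in $L^1$ and
  uniformly integrable. By (N1) and the monotone and dominated convergence properties of $E$, the
  norm of $X$ has the Fatou property and is order continuous. Hence $X$ is a separable r.i.\
  function space without a sublattice isomorphic to $c_0$.
  Let $(f_i)$ be a disjoint sequence in the unit ball. Then $\|f_i\|_1\to0$, so the vectors
  $(N_k(f_i))_k$ tend to $0$ coordinatewise. By~\eqref{eq:hump} and Lemma~\ref{lem:average} with
  $\eta=1$ and $y_i''=0$, for each $m$ some sum of $m$ of the $f_i$ has norm at most $1+14\sqrt m$.
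  So $X$ has no sublattice isomorphic to $\ell^1$ either, and it is reflexive
  by~\cite[Theorem~1.c.5]{lt}.

  To prove~\eqref{eq:rigid}, assume $\|T\|=1$. Let $(\xi_i)$ be independent random signs, $a$ an
  $n$-special vector, and $g_i\in X$. By~\eqref{eq:special} and Jensen's inequality,
  \begin{equation}\label{eq:lower}
    \cond\Big\|\sum_i\xi_ia_ig_i\Big\|_X
    \ge\sum_ka_k\cond N_k\Big(\sum_i\xi_ia_iTg_i\Big)
    \ge\sum_ka_k^2\,N_k(Tg_k).
  \end{equation}
  If $\|g_i\|_\infty\le1$ for all $i$, then by Khintchine's inequality in $L^q$ the left hand side is
  at most $C_q\sqrt n$. Since $\sum_ka_k^2=n$, and every infinite set supports $n$-special vectors
  for all $n$, it follows that
  \begin{equation}\label{eq:bounded}
    \lim_{k\to\infty}\ \sup_{\|g\|_\infty\le1}N_k(Tg)=0.
  \end{equation}

  Now suppose that~\eqref{eq:rigid} fails. Then there are $\varepsilon>0$, $\alpha\ge0$, an infinite
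  set $A$ and functions $f_k$, $k\in A$, in the unit ball of $X$ with
  \begin{equation*}
    N_k(f_k)\le\alpha\qquad\text{and}\qquad N_k(Tf_k)\ge\alpha+3\varepsilon.
  \end{equation*}
  Put $g_k=f_k\one_{\{|f_k|>h_k\}}$, where $h_k\to\infty$ so slowly that $N_k(T(f_k-g_k))\to0$.
  This is possible by~\eqref{eq:bounded}. After removing finitely many elements of $A$, we have
  $N_k(Tg_k)\ge\alpha+2\varepsilon$ for all $k\in A$. By uniform integrability, $\|g_k\|_1\to0$.
  Hence the vectors $y_i=(N_k(g_i))_k$, $i\in A$, satisfy the hypotheses of
  Lemma~\ref{lem:coding}. For the $n$-special vector $a$ provided by that lemma,
  \eqref{eq:lower} gives
  \begin{equation*}
    (\alpha+2\varepsilon)n
    \le\cond\Big\|\sum_i\xi_ia_ig_i\Big\|_X
    \le\Big\|\sum_ia_iy_i\Big\|_E
    \le(\alpha+\varepsilon)n,
  \end{equation*}
  which is absurd.
\end{proof}

\section{Complemented subspaces distinguished by a Fredholm index}\label{sec:index}

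\noindent
We now specify the norms $N_k$ and the projections. Then we convert Theorem~\ref{thm:rigid} into a
matrix representation of the operators on $X$, see Theorem~\ref{thm:matrix}, from which both main
results follow. The exponent $1<q<\infty$ is fixed throughout.

\subsection{The space $X$ and its projections}\label{subsec:space}\hfill\\
\noindent
For $t>0$ and $f\in L^1$, the $K$-functional of the couple $(L^1,L^q)$ is
\begin{equation}\label{eq:K}
  \begin{aligned}
    K(t,f)&=\inf\{\|f-g\|_1+t\|g\|_q:g\in L^q\}\\
    &=\sup\Big\{\Big|\int f\psi\Big|:\|\psi\|_\infty\le1,\ \|\psi\|_{q'}\le t\Big\},
  \end{aligned}
\end{equation}
where the second line is the duality between sums and intersections, see~\cite[Section~2.7]{bl}.
Each $K(t,\cdot)$ is an r.i.\ norm. The function $K(t,f)$ is non-decreasing in $t$, and $K(t,f)/t$ is
non-increasing.

Let $\mathscr J$ be the set of all triples $j=(d,M,l)$ of integers with $d\ge2$, $M\ge1$ and
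$1\le l\le d$. The $d$ triples with given $(d,M)$ form a \emph{group}. We choose numbers
$0<t_j<1$ such that $t_{d,M,1}>\dots>t_{d,M,d}$ and
\begin{equation}\label{eq:sparse}
  \sum_{j=(d,M,l)}2^{d+1}M\,(t_j^{1/2}+\rho_j)\le1,
  \qquad\text{where}\quad
  \rho_j=\sum_{j'\ne j}\min(t_j/t_{j'},t_{j'}/t_j)^{1/2}.
\end{equation}
It suffices to enumerate $\mathscr J$ group by group and to let $t_j$ decrease fast enough.
For $j=(d,M,l)$ we put
\begin{equation*}
  \nu_j(f)=\frac{K(t_j,f)}{t_j^{1/2}},\qquad
  \nu_j^0(f)=\frac{K(Mt_j,f)}{t_j^{1/2}},\qquad
  \nu_j^1(f)=\frac{MK(t_j/M,f)}{t_j^{1/2}}.
\end{equation*}
The norms $\nu_j^0$ and $\nu_j^1$ are localized versions of the norms of $L^1$ and $L^q$,
respectively. For $e\in\{0,1\}$ we have
\begin{equation}\label{eq:nu}
  \nu_j\le\nu_j^e\le M\nu_j,\qquad
  \nu_j^0(f)\le t_j^{-1/2}\|f\|_1,\qquad
  \nu_j^1(f)\le t_j^{1/2}\|f\|_q.
\end{equation}
For $(d,M,l)\in\mathscr J$ and $\omega\in\{0,1\}^d$ we define
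\begin{equation}\label{eq:N}
  N_{d,M,l,\omega}=\nu_{d,M,l}^{\omega_l}+\frac1d\sum_{r=1}^d\nu_{d,M,r}^{\omega_r}.
\end{equation}
Let $(N_k)$ be any enumeration of these norms. Condition (N1) is clear, and (N2) follows from
\begin{equation*}
  \sum_kN_k(f)\le\sum_{j=(d,M,l)}2^{d+1}M\nu_j(f)\le\|f\|_q.
\end{equation*}
If $\sup_kN_k(f)\le1$, then~\eqref{eq:K} gives $\int_A|f|\le K(t_j,f)\le t_j^{1/2}$ whenever
$|A|\le t_j^{q'}$. This proves (N3).
\emph{From now on, $X$ is the space~\eqref{eq:X} built from the norms~\eqref{eq:N}.}

By~\eqref{eq:sparse} there are disjoint intervals $A_j\subset[0,1/2)$ with $|A_j|=t_j^{q'}$. Put
\begin{equation*}
  v_j=t_j^{1/2}|A_j|^{-1}\one_{A_j}
  \qquad\text{and}\qquad
  v_j^*(f)=t_j^{-1/2}\int_{A_j}f.
\end{equation*}
This system is biorthogonal, and $|v_j^*(f)|\le\nu_j(f)$. Since $\|v_j\|_1=t_j^{1/2}$ and
$\|v_j\|_q=t_j^{-1/2}$, we obtain from~\eqref{eq:nu} that
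\begin{equation}\label{eq:cross}
  \nu_j^e(v_j)\le1
  \qquad\text{and}\qquad
  \nu_j^e\Big(\sum_{j'\ne j}c_{j'}v_{j'}\Big)\le M\rho_j\sup_{j'}|c_{j'}|
\end{equation}
for $j=(d,M,l)$ and bounded scalars $(c_{j'})$. By~\eqref{eq:sparse}, there are therefore numbers
$\delta_k\ge0$ with $\sum_k\delta_k\le1$ such that, if $N_k$ belongs to the group $(d,M)$,
\begin{equation}\label{eq:N-on-v}
  N_k\Big(\sum_jc_jv_j\Big)\le2\max_{1\le l\le d}|c_{d,M,l}|+\delta_k\sup_j|c_j|.
\end{equation}
For $\Gamma\subset\{2,3,\dots\}$ we define
\begin{equation*}
  u_{d,M}=\sum_{l=1}^dv_{d,M,l},\qquad
  u_{d,M}^*=\frac1d\sum_{l=1}^dv_{d,M,l}^*,\qquad
  P_\Gamma f=\sum_{d\in\Gamma}\sum_{M=1}^\infty u_{d,M}^*(f)\,u_{d,M}.
\end{equation*}

\begin{lem}\label{lem:projection}
  The map $P_\Gamma$ is a positive projection of norm at most $3$ from $X$ onto the closed span of
  the disjointly supported functions $u_{d,M}$, $d\in\Gamma$, $M\in\N$.
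\end{lem}

\begin{proof}
  For each $N_k$ belonging to the group $(d,M)$ we have
  \begin{equation*}
    |u_{d,M}^*(f)|\le\frac1d\sum_{l=1}^d\nu_{d,M,l}(f)\le N_k(f)\le\|f\|_X.
  \end{equation*}
  So~\eqref{eq:N-on-v} gives $N_k(P_\Gamma f)\le2N_k(f)+\delta_k\|f\|_X$ for all $k$, and hence
  $\|P_\Gamma f\|_X\le3\|f\|_X$. The series converges in $X$ by order continuity, and $P_\Gamma$ is
  a projection by biorthogonality.
\end{proof}

\subsection{The limit spaces}\label{subsec:limit}\hfill\\
\noindent
Fix $d\ge2$ and a free ultrafilter $\mathscr U$ on $\N$. All limits along $\mathscr U$ are taken in
the variable $M$. We abbreviate $t_{d,M,l}$, $\rho_{d,M,l}$ and $\nu_{d,M,l}^e$ by $t_l$, $\rho_l$
and $\nu_l^e$; these still depend on $M$. By~\eqref{eq:sparse}, $M\rho_l\to0$ as $M\to\infty$.

Let $\mathscr X$ be the vector lattice of all bounded sequences $f=(f_M)$ in $X$, and write
$\|f\|=\sup_M\|f_M\|_X$. For $1\le l\le d$, $\tau>0$ and $e\in\{0,1\}$ we define the seminorms
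\begin{equation*}
  K_l(\tau,f)=\ulim\frac{K(\tau t_l,f_M)}{t_l^{1/2}},\qquad
  |f|_{l,e}=\sup_{\tau>0}\frac{K_l(\tau,f)}{\tau^e},\qquad
  \bar\nu_l^e(f)=\ulim\nu_l^e(f_M).
\end{equation*}
The monotonicity properties of the $K$-functional give
\begin{equation}\label{eq:compare}
  K_l(1,f)\le|f|_{l,e}\le\bar\nu_l^e(f)\le\|f\|,
  \qquad
  K_l(\tau,f)\le\max(1,\tau)K_l(1,f).
\end{equation}
In particular, $K_l(1,\cdot)$, $|\cdot|_{l,0}$ and $|\cdot|_{l,1}$ have the same kernel. Let $Y_l$
be the quotient of $\mathscr X$ by this kernel, let
\begin{equation*}
  Y=Y_1\oplus\dots\oplus Y_d,
\end{equation*}
and let $\pi:\mathscr X\to Y$ be the map whose components are the quotient maps. The vector space
$Y$ carries the two norms $|y|_e=\sum_l|y_l|_{l,e}$, $e=0,1$. We denote the completions by $Y^0$
and $Y^1$.

\begin{lem}\label{lem:completions}
  The space $Y^0$ is isomorphic to a space $L^1(\mu)$, and $Y^1$ is reflexive.
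\end{lem}

\begin{proof}
  It suffices to treat each $Y_l$. For non-negative $g,h\in L^1$, taking the maximum of two
  non-negative test functions in~\eqref{eq:K} shows that $K(t,g)+K(t,h)\le K(2t,g+h)$. Hence the
  lattice seminorm $|\cdot|_{l,0}=\lim_{\tau\to\infty}K_l(\tau,\cdot)$ is additive on the positive
  cone of $\mathscr X$. The first assertion follows from Kakutani's
  theorem~\cite[Theorem~1.b.2]{lt}.

  Let $\mathscr D$ be the space of all sequences $\psi=(\psi_M)$ with
  $\sup_M(\|\psi_M\|_{q'}+t_l\|\psi_M\|_\infty)<\infty$, equipped with the seminorm
  $\ulim\|\psi_M\|_{q'}$. The associated normed space is a subspace of an ultrapower of $L^{q'}$.
  It is therefore uniformly convex, and its dual is reflexive. By~\eqref{eq:K},
  \begin{equation*}
    \frac{K(\tau t_l,f_M)}{\tau t_l^{1/2}}
    =\sup\Big\{t_l^{1/2}\Big|\int f_M\psi_M\Big|:
    \|\psi_M\|_{q'}\le1,\ t_l\|\psi_M\|_\infty\le1/\tau\Big\}.
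  \end{equation*}
  Thus $|f|_{l,1}$ is the norm of the functional $\psi\mapsto\ulim t_l^{1/2}\int f_M\psi_M$ on
  $\mathscr D$, and $(Y_l,|\cdot|_{l,1})$ embeds isometrically into a reflexive space.
\end{proof}

We will cut functions into pieces as in the fundamental lemma of interpolation
theory~\cite[Section~3.3]{bl}. Let $g\in L^1$. Since $L^q$ is reflexive, the infimum defining $K(t,g)$
is attained, so there is a function $g^t$ with $\|g^t\|_1+t\|g-g^t\|_q=K(t,g)$. Replacing $g^t(x)$
by the nearest point of the segment from $0$ to $g(x)$, we may assume $|g^t|\le|g|$. Put $g^0=0$,
$g^\infty=g$, and $g[s,t]=g^t-g^s$ for $0\le s\le t\le\infty$. Then $|g[s,t]|\le2|g|$, and
\begin{equation}\label{eq:cut}
  \|g[s,t]\|_1\le2K(t,g)\quad\text{if $t<\infty$},
  \qquad
  \|g[s,t]\|_q\le\frac2sK(s,g)\quad\text{if $s>0$}.
\end{equation}

\begin{lem}\label{lem:split}
  Let $f\in\mathscr X$.
  \begin{enumerate}[(i)]
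  \item For each $l$ there is a $g\in\mathscr X$ with $K_l(1,f-g)=0$ and $K_r(1,g)=0$ for $r\ne l$.
    Consequently, $\pi$ is surjective.
  \item For each $\tau\ge1$ there is a decomposition $f=\sum_{l=1}^dg_l+\sum_{l=0}^dh_l$ in
    $\mathscr X$ such that, for $e=0,1$,
    \begin{align}
      \bar\nu_l^e(g_l)&\le2|f|_{l,e},
      &\bar\nu_r^e(g_l)&=0\quad\text{for $r\ne l$},\label{eq:g}\\
      \bar\nu_r^0(h_l)&\le2\|f\|/\tau\quad\text{for $r\le l$},
      &\bar\nu_r^1(h_l)&\le2\|f\|/\tau\quad\text{for $r>l$}.\label{eq:h}
    \end{align}
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $1\le\tau\le M$ and $G=f_M[t_l/\tau,\tau t_l]$. By~\eqref{eq:cut},
  \begin{equation}\label{eq:G}
    t_l^{-1/2}\|G\|_1\le\frac{2K(\tau t_l,f_M)}{t_l^{1/2}}\le2\|f\|,
    \qquad
    t_l^{1/2}\|G\|_q\le\frac{2\tau K(t_l/\tau,f_M)}{t_l^{1/2}}\le2\|f\|.
  \end{equation}
  Hence~\eqref{eq:nu} yields
  \begin{equation}\label{eq:G-far}
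    \nu_r^e(G)\le2M\min(t_l/t_r,t_r/t_l)^{1/2}\|f\|\le2M\rho_l\|f\|,\qquad r\ne l.
  \end{equation}

  (i) Take $g_M=f_M[t_l/M,Mt_l]$. By~\eqref{eq:G-far}, $K_r(1,g)=0$ for $r\ne l$. Moreover,
  \begin{equation*}
    K(t_l,f_M-g_M)\le\|f_M^{t_l/M}\|_1+t_l\|f_M-f_M^{Mt_l}\|_q
    \le\frac{t_l^{1/2}}M\big(\nu_l^1(f_M)+\nu_l^0(f_M)\big),
  \end{equation*}
  so $K_l(1,f-g)=0$.

  (ii) Put $t_0=\infty$ and $t_{d+1}=0$. For all but finitely many $M$ we have $M\ge\tau$ and
  $\tau t_{l+1}\le t_l/\tau$ for all $l$. For these $M$ we define
  \begin{equation*}
    (g_l)_M=f_M[t_l/\tau,\tau t_l]
    \qquad\text{and}\qquad
    (h_l)_M=f_M[\tau t_{l+1},t_l/\tau],
  \end{equation*}
  and for the other $M$ we decompose $f_M$ arbitrarily. The pieces add up to $f$,
  and~\eqref{eq:g} follows from~\eqref{eq:nu}, \eqref{eq:G} and~\eqref{eq:G-far}.
  Since $t_r$ decreases with $r$, \eqref{eq:nu} and~\eqref{eq:cut} give
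  \begin{align*}
    \bar\nu_r^0(h_l)&\le2K_l(1/\tau,f)\le2|f|_{l,1}/\tau,&&r\le l,\\
    \bar\nu_r^1(h_l)&\le2K_{l+1}(\tau,f)/\tau\le2|f|_{l+1,0}/\tau,&&r>l.
  \end{align*}
  This proves~\eqref{eq:h}.
\end{proof}

\subsection{Operators on $X$ as matrices}\hfill\\
\noindent
An operator $T$ on $X$ acts on $\mathscr X$ by $Tf=(Tf_M)$. We show that this action passes to $Y$.

\begin{thm}\label{thm:matrix}
  For each bounded operator $T$ on $X$ there is a unique linear map $\widehat T:Y\to Y$ with
  $\widehat T\pi=\pi T$, and $T\mapsto\widehat T$ is a unital algebra homomorphism.
  The entries $T_{lr}:Y_r\to Y_l$ of $\widehat T$ satisfy
  \begin{align}
    |T_{ll}y|_{l,e}&\le4\|T\|\,|y|_{l,e},\label{eq:diag}\\
    |T_{lr}y|_{l,e}&\le\frac{2\|T\|}d\,|y|_{r,e'},\qquad l\ne r,\label{eq:off}
  \end{align}
  for all $e,e'\in\{0,1\}$. If $d\notin\Gamma$, then $\widehat P_\Gamma=0$. If $d\in\Gamma$, then
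  $\widehat P_\Gamma$ is a projection of rank one with
  \begin{equation}\label{eq:P-hat}
    |(P_\Gamma)_{lr}y|_{l,e}\le\frac1d\,|y|_{r,e'}
    \qquad\text{for all $l,r,e,e'$}.
  \end{equation}
\end{thm}

\begin{proof}
  Fix $l$ and $\omega\in\{0,1\}^d$. As $M\to\infty$, the position of $N_{d,M,l,\omega}$ in the
  sequence $(N_k)$ tends to infinity. So Theorem~\ref{thm:rigid} and~\eqref{eq:compare} give
  \begin{equation}\label{eq:limit-rigid}
    |Tg|_{l,\omega_l}\le\|T\|\Big(\bar\nu_l^{\omega_l}(g)
    +\frac1d\sum_{r=1}^d\bar\nu_r^{\omega_r}(g)\Big),\qquad g\in\mathscr X.
  \end{equation}
  We claim that
  \begin{equation}\label{eq:key}
    |Tf|_{l,\omega_l}\le2\|T\|\Big(|f|_{l,\omega_l}+\frac1d\sum_{r=1}^d|f|_{r,\omega_r}\Big),
    \qquad f\in\mathscr X.
  \end{equation}
  Denote the right hand side by $C$. Given $\tau\ge1$, decompose $f$ as in
  Lemma~\ref{lem:split}~(ii) and put $g=\sum_rg_r$. By~\eqref{eq:g} and~\eqref{eq:limit-rigid},
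  $|Tg|_{l,\omega_l}\le C$. To $h_r$ we apply~\eqref{eq:limit-rigid} with $\omega$ replaced by the
  sequence of $r$ zeros followed by $d-r$ ones. By~\eqref{eq:h} and~\eqref{eq:compare}, this yields
  $K_l(1,Th_r)\le4\|T\|\|f\|/\tau$. Hence, for each $s>0$,
  \begin{equation*}
    K_l(s,Tf)\le s^{\omega_l}C+4(d+1)\max(1,s)\|T\|\|f\|/\tau.
  \end{equation*}
  We let $\tau\to\infty$, divide by $s^{\omega_l}$ and take the supremum over $s$ to
  obtain~\eqref{eq:key}.

  By~\eqref{eq:key}, $T$ leaves $\ker\pi$ invariant. Since $\pi$ is surjective, $\widehat T$ exists,
  is unique, and depends linearly and multiplicatively on $T$. Applying~\eqref{eq:key} to those $f$
  for which $\pi f\in Y_r$ gives~\eqref{eq:diag} and~\eqref{eq:off}. Here we use that $\omega_l$ and
  $\omega_r$ can be chosen independently if $l\ne r$.

  By~\eqref{eq:N-on-v}, $u=(u_{d,M})_M$ belongs to $\mathscr X$, and by~\eqref{eq:cross},
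  $|u|_{l,e}\le1$. The functional $u^*(f)=\ulim u_{d,M}^*(f_M)$ satisfies
  \begin{equation*}
    u^*(u)=1\qquad\text{and}\qquad|u^*(f)|\le\frac1d\sum_{r=1}^dK_r(1,f).
  \end{equation*}
  In particular, $u^*(f)$ depends only on $\pi f$, and $\pi u\ne0$. By~\eqref{eq:cross}, the terms of
  $P_\Gamma f_M$ which come from groups other than $(d,M)$ form a sequence in $\ker\pi$. Thus
  $\pi P_\Gamma f=0$ if $d\notin\Gamma$, and $\pi P_\Gamma f=u^*(f)\,\pi u$ if $d\in\Gamma$.
  The remaining assertions follow.
\end{proof}

\subsection{The index obstruction -- Proof of Theorem~\ref{thm:many}}\hfill\\
\noindent
We define $Z_\Gamma=\ker P_\Gamma$. This subspace is complemented by Lemma~\ref{lem:projection}.
It contains all functions in $X$ supported on $[1/2,1]$, and these form a complemented copy of $X$.
This proves~(i).

To prove~(ii), let $S:Z_\Gamma\to Z_\Delta$ be an isomorphism. The operators $U=S(\Id-P_\Gamma)$ and
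$V=S^{-1}(\Id-P_\Delta)$ on $X$ satisfy
\begin{equation*}
  VU=\Id-P_\Gamma\qquad\text{and}\qquad UV=\Id-P_\Delta.
\end{equation*}
Suppose that the symmetric difference of $\Gamma$ and $\Delta$ is infinite. By symmetry, we may assume
that there is a $d\in\Delta\setminus\Gamma$ with
\begin{equation}\label{eq:d}
  d>4\|U\|\|V\|+1.
\end{equation}
Theorem~\ref{thm:matrix}, applied with this $d$, g ives
\begin{equation}\label{eq:relations}
  \widehat V\widehat U=\Id\qquad\text{and}\qquad\widehat U\widehat V=\Id-\widehat P_\Delta,
\end{equation}
where $\widehat P_\Delta$ is a projection of rank one. All these maps extend to bounded operators on
$Y^0$. There $\widehat U$ is injective and its range is $\ker\widehat P_\Delta$, so it is a Fredholm
operator of index $-1$. Write $\widehat U=D+O$, where $D$ is the diagonal part of the matrix
$(U_{lr})$.

\subsubsection*{The operator $D$ has index $0$}
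The diagonal entries of~\eqref{eq:relations} are
\begin{equation*}
  V_{ll}U_{ll}=\Id-\sum_{r\ne l}V_{lr}U_{rl},
  \qquad
  U_{ll}V_{ll}=\Id-(P_\Delta)_{ll}-\sum_{r\ne l}U_{lr}V_{rl}.
\end{equation*}
By~\eqref{eq:off}, \eqref{eq:P-hat} and~\eqref{eq:d}, both products are within distance
$(4\|U\|\|V\|+1)/d<1$ of the identity on the completion of $(Y_l,|\cdot|_{l,0})$. Hence each $U_{ll}$
is invertible on this completion, and $D$ is invertible on $Y^0$.

\subsubsection*{The operators $D$ and $\widehat U$ have the same index}
Let $\mathscr A$ be the algebra of linear maps on $Y$ which are bounded for $|\cdot|_0$ and for
$|\cdot|_1$. Let $\mathscr I$ consist of those maps which are bounded from $(Y,|\cdot|_{e'})$ to
$(Y,|\cdot|_e)$ for all four choices of $e,e'$. Then $\mathscr I$ is a two-sided ideal in
$\mathscr A$. By Theorem~\ref{thm:matrix}, $\widehat U,\widehat V\in\mathscr A$ and
$O,\widehat P_\Delta\in\mathscr I$.

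Let $R\in\mathscr I$. As an operator on $Y^0$, its square factors through $Y^1$, so $R^2$ is weakly
compact by Lemma~\ref{lem:completions}. By the Dunford--Pettis theorem, the square of a weakly compact
operator on a space $L^1(\mu)$ is compact. Thus $R^4$ is compact on $Y^0$. Since
$\Id-R^4=(\Id-R)(\Id+R+R^2+R^3)$ with commuting factors, $\Id-R$ is Fredholm on $Y^0$.

Now put $U_s=\widehat U-sO$ for $0\le s\le1$. By~\eqref{eq:relations},
\begin{equation*}
  \widehat VU_s=\Id-s\widehat VO
  \qquad\text{and}\qquad
  U_s\widehat V=\Id-(\widehat P_\Delta+sO\widehat V).
\end{equation*}
Both operators are of the form $\Id-R$ with $R\in\mathscr I$. Hence every $U_s$ is Fredholm on $Y^0$.
The index is constant along this norm continuous path, so $U_0=\widehat U$ and $U_1=D$ have the same
index.

We have arrived at the contradiction $-1=0$, which proves~(ii). The last assertion of the theorem
follows by letting $\Gamma$ run through an almost disjoint family of continuum many infinite sets.
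\hfill\qedsymbol

\subsection{$X$ is not primary -- Proof of Theorem~\ref{thm:main}}\hfill\\
\noindent
By Theorem~\ref{thm:rigid}, $X$ is a separable, reflexive r.i.\ function space. Let $P=P_\Gamma$ with
$\Gamma=\{2,3,\dots\}$. By Lemma~\ref{lem:projection}, $P$ has the stated form, and by
Theorem~\ref{thm:many}, $(\Id-P)(X)=Z_\Gamma$ is not isomorphic to $Z_\emptyset=X$.

If $P(X)$ were isomorphic to $X$, we would have $\Id=SPR$ for some operators $R,S$ on $X$. By
Theorem~\ref{thm:matrix} with $d=2$, the identity on $Y=Y_1\oplus Y_2$ would then have rank at most
one. But both summands are non-zero, because $K_l(1,u)\ge\ulim v_{2,M,l}^*(u_{2,M})=1$.

It remains to compute the Boyd indices. The dilation $D_s$ has norm at most $\max(s,s^{1/q})$ on
both $L^1$ and $L^q$. The same bound therefore holds for each $K(t,\cdot)$, and thus on $X$.
For the reverse estimate, let $j=(2,M,1)$. Eight of the norms $N_k$ belong to the group $(2,M)$, so
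$\|v_j\|_X\le17$ by~\eqref{eq:N-on-v}. From~\eqref{eq:K} we see that
$K(t,\one_B)=\min(|B|,t|B|^{1/q})$. Hence, for fixed $s$ and large $M$, the decreasing rearrangement
$w$ of $v_j$ satisfies $\nu_j^0(D_sw)=s$ and $\nu_j^1(D_sw)=s^{1/q}$. Altogether,
\begin{equation*}
  \tfrac1{17}\max(s,s^{1/q})\le\|D_s:X\to X\|\le\max(s,s^{1/q}),\qquad s>0,
\end{equation*}
so $p_X=1$ and $q_X=q$. By duality, the r.i.\ function space $X^*$ has Boyd indices $q'$ and
$\infty$, see~\cite[Section~2.b]{lt}. Since $X$ is reflexive, neither $P^*(X^*)$ nor
$(\Id-P^*)(X^*)$ is isomorphic to $X^*$.\hfill\qedsymbol

\begin{rem}
  The endpoint $L^1$ enters through the Dunford--Pettis theorem. For a couple $(L^p,L^q)$ with
  $1<p<q<\infty$, the Rademacher projection is bounded from either space to either space. The
  analogue of $\mathscr I$ then contains projections of infinite rank, and the index argument breaks
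  down, in accordance with~\cite[Theorem~2.d.11]{lt}.
\end{rem}

\begin{rem}
  Laustsen~\cite{laustsen} showed that the group $K_0$ of the algebra of bounded operators vanishes
  for every primary space which is isomorphic to its square. For our space, $X\cong X\oplus X$ and
  Theorem~\ref{thm:many}~(i) give $Z_\Gamma\oplus X^n\cong Z_\Gamma$ for all $n$. By
  Theorem~\ref{thm:many}~(ii), the projections $\Id-P_\Gamma$ therefore represent continuum many
  different elements of this group.
\end{rem}

\end{document}
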